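\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.24in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\C}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\dd}{\mathrm d}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\St}{\operatorname{St}}
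\newcommand{\Co}{\operatorname{Co}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\bdel}{\bar\partial}
\newcommand{\bBox}{\overline\Box}
\newcommand{\bO}{\overline\Omega}
\title[Euler characteristic and boundary segments]{Euler characteristic and boundary segments\\of convex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M=\Omega/\Gamma$ be a closed properly convex real projective manifold of dimension $2m$. We study the equality case of the inequality $(-1)^m\chi(M)\geq0$, which we prove along the way. If $\chi(M)=0$, then every point of $\Omega$ lies in a simplex whose edges are all contained in $\partial\Omega$, and some boundary point is the common endpoint of $m+1$ linearly independent boundary segments. Strict inequality can therefore be certified at a single point of $\Omega$, with no hyperbolicity assumption on $\Gamma$. Both statements follow from a coincidence theorem for $\partial\Omega$. Its proof rests on a vanishing theorem for flat $L^2$-cohomology with supports in half-spaces.
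\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The sign problem of Chern, Hopf and Thurston asks whether a closed aspherical $2m$-manifold satisfies
\begin{equation}\label{eq:Hopf}
 (-1)^m\chi(M)\geq0,
\end{equation}
and whether some form of negative curvature makes the inequality strict. Both parts have a positive answer for Riemannian four-manifolds under the corresponding assumptions on sectional curvature \cite{Chern}, and Gromov obtained the strict inequality for K\"ahler hyperbolic manifolds \cite{Gro}.

We consider closed properly convex projective manifolds $M=\Omega/\Gamma$. Here $\Omega\subset\RP^n$ is a bounded convex open subset of an affine chart, and $\Gamma$ is a discrete group of projective automorphisms of $\Omega$ acting freely and cocompactly. Tamburelli \cite{Tam} recently proved \eqref{eq:Hopf} for these manifolds when $n=4$. His theorem does not say when equality holds. In the oriented four-dimensional case every positive even value of $\chi$ occurs \cite{RSS}, and in all dimensions $\chi$ vanishes when $\Omega$ is reducible \cite[Fact~2.15]{LMR}.

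Our main result says that the Euler characteristic can vanish only if $\Omega$ is filled up by the convex hulls of its boundary segments. A \emph{boundary segment} is a nondegenerate closed segment contained in $\partial\Omega$. For $v\in\partial\Omega$, define the \emph{star} of $v$ and its convex hull by
\[
 \St(v)=\{x\in\bO:[v,x]\subset\partial\Omega\},
 \qquad \Co(v)=\operatorname{conv}\St(v).
\]

\begin{maintheorem}\label{thm:main}
Let $M=\Omega/\Gamma$ be a closed properly convex real projective manifold of dimension $2m\geq2$. Then $(-1)^m\chi(M)\geq0$. If $\chi(M)=0$, then:
\begin{enumerate}
\item[(a)] every point of $\Omega$ lies in a simplex which has all its edges, and one of its facets, in $\partial\Omega$;
\item[(b)] every nonempty open subset of $\Omega$ meets a set $\Co(v)$ of dimension at least $m+1$.
\end{enumerate}
\end{maintheorem}

This gives several criteria for the strict inequality.

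\begin{maincorollary}\label{cor:strict}
For $M$ as above, $(-1)^m\chi(M)>0$ in each of the following cases.
\begin{enumerate}
\item[(i)] Some point of $\Omega$ lies on no chord whose endpoints are joined by a path of two boundary segments.
\item[(ii)] The simplices that meet $\Omega$ and have all their edges in $\partial\Omega$ are contained in countably many hyperplanes.
\item[(iii)] The boundary segments through any given point span a projective subspace of dimension at most $m$.
\item[(iv)] The union of the boundary segments has covering dimension less than $m$.
\item[(v)] Some closed set that meets no boundary segment disconnects $\partial\Omega$.
\end{enumerate}
\end{maincorollary}

In the terminology of Islam \cite{Islam}, condition (i) says that all projective geodesics through one point have rank one. It is a projective counterpart of negative curvature at a single point. Conditions (i)--(iv) do not ask that properly embedded simplices be isolated or periodic, and they allow arbitrarily long chains of boundary segments. Condition (v) holds whenever $\Omega$ is strictly convex or $\Gamma$ is relatively hyperbolic; see Example~\ref{ex:relhyp}.

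In view of Zimmer's rank rigidity theorem \cite{Zimmer}, we expect that in even dimensions $\chi(M)=0$ if and only if $\Omega$ is reducible or symmetric of rank at least two. We do not prove this. Theorem~\ref{thm:main} reduces it to a question of convex geometry, stated at the end of Section~\ref{sec:euler}.

\subsection*{A coincidence theorem}

Both conclusions of Theorem~\ref{thm:main} come from one topological statement. Homology is taken with real coefficients. We call a space \emph{$j$-acyclic} if it is nonempty and its reduced homology vanishes in degrees at most $j$.

\begin{maintheorem}\label{thm:coincidence}
Let $M$ be as in Theorem~\ref{thm:main}, with $\chi(M)=0$. Let $(K_v)_{v\in\partial\Omega}$ be a Hausdorff continuous family of nonempty compact convex subsets of $\bO$. Then $K_v\setminus\Co(v)$ fails to be $(m-2)$-acyclic for some $v$. In particular, every continuous map $f:\partial\Omega\to\bO$ satisfies $f(v)\in\Co(v)$ for some $v$.
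\end{maintheorem}

We were guided by an analogy between $(-1)^m\chi(M)$ and the invariant $g_m$ of a $2m$-polytope. Murai--Nevo \cite{MN} proved that a simplicial $2m$-polytope with $g_m=0$ has a triangulation whose $m$-skeleton lies in the boundary. Adiprasito--Nevo--Samper \cite{ANS} and Adiprasito--Burens--Nevo \cite{ABN} bound $g$-numbers from below by the topology of subsets of the boundary. No result about polytopes is used here.

\subsection*{Cohomology with supports in half-spaces}

As in \cite{Tam}, we compute the Euler characteristic with coefficients in an exterior power of the holonomy, and we work with double forms on the Cheng--Yau cone, following Akagawa \cite{Akagawa}. Suppose that $M$ is oriented, so that $\Gamma$ lifts to $\SL(V)$ with $V=\R^{2m+1}$, and put
\[
 W=\Lambda^{m+1}V^*.
\]
Square integrability of $W$-valued forms on $\Omega$ refers to $\Gamma$-invariant metrics on $\Omega$ and on $\Omega\times W$. The choice is irrelevant because $M$ is compact. What we need beyond a vanishing theorem is control of supports.

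\begin{maintheorem}\label{thm:support}
Let $M$ be oriented, let $\ell$ be an affine function on a chart in which $\Omega$ is bounded, and let $\varepsilon>0$. Every closed $W$-valued $L^2$-form on $\Omega$ of degree $q>m$ with support in $\{\ell\geq\varepsilon\}$ has an $L^2$ primitive with support in $\{\ell\geq-\varepsilon\}$.
\end{maintheorem}

To prove it, we regard the half-space as a convex domain in its own right and apply a weighted estimate of Donnelly--Fefferman type \cite{DF,BC} on the cone over it. Used on $\Omega$ and on the dual domain, Theorem~\ref{thm:support} completes cones over $(m-1)$-cycles to closed $L^2$-forms with values in $W$ and $W^*$. If $\chi(M)=0$, all intersection numbers between these forms vanish. A family $(K_v)$ violating Theorem~\ref{thm:coincidence} would produce a linear combination of them equal to $\pm1$.

\subsection*{Organization of the paper}

Section~\ref{sec:cone} collects the facts we use about the Cheng--Yau metric. Section~\ref{sec:double} proves the weighted estimate. Section~\ref{sec:support} deduces Theorem~\ref{thm:support} and the inequality \eqref{eq:Hopf}. Section~\ref{sec:coincidence} proves Theorem~\ref{thm:coincidence}, and Section~\ref{sec:euler} derives Theorem~\ref{thm:main} and Corollary~\ref{cor:strict}.

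\section{The Cheng--Yau cone and its dual}\label{sec:cone}

Throughout, $n=2m$, $N=n+1$ and $V=\R^N$. Passing to the orientation cover changes neither $\Omega$ nor the sign of $\chi(M)$, so we assume that $M$ is oriented. We then identify $\Gamma$ with its lift to $\SL(V)$ preserving a convex cone $\C$ over $\Omega$. Exterior derivatives are understood in the sense of distributions. The symbols $\lesssim$ and $\asymp$ denote comparisons up to constants independent of the point.

\subsection{The canonical potential}

In this subsection and the next, $\C\subset V$ is any open convex cone containing no line. For $x\in\C$ and $w\in V$, set
\[
 \|w\|_x=\inf\{s>0:sx+w\in\C\text{ and }sx-w\in\C\}.
\]

\begin{theorem}\label{thm:CY}
There is a unique smooth function $\phi$ on $\C$, tending to $+\infty$ at $\partial\C$, whose Hessian $g$ is positive definite and satisfies $\det g=e^{2\phi}$. It has the following properties.
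\begin{enumerate}
\item The metric $g$ is complete, and $\phi\circ A=\phi-\log|\det A|$ for every linear automorphism $A$ of $\C$.
\item One has $|w|_g\asymp\|w\|_x$ for $w\in T_x\C$, with constants depending only on $N$.
\item The map $x\mapsto-\dd\phi_x$ is a diffeomorphism onto the open dual cone $\C^*$.
\end{enumerate}
\end{theorem}

Existence, uniqueness and (1) go back to Cheng--Yau \cite{CY}; see \cite{Fox}. Hildebrand \cite{Hil} and Fox \cite{Fox} showed that $\phi$ is a logarithmically homogeneous self-concordant barrier with parameter $N$. Properties (2) and (3) hold for every such barrier \cite[Chapter~2]{NN}. For (2), see also \cite{BH}.

By (1), dilations are isometries of $g$, and
\[
 u=e^{-\phi/N}=(\det g)^{-1/(2N)}
\]
is homogeneous of degree one. Differentiating the homogeneity relation shows that the Euler field $H_x=x$ satisfies $\dd\phi(H)=-N$ and $g(H,\cdot)=-\dd\phi$. Hence $|H|_g^2=|\dd\phi|_g^2=N$, and
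\begin{equation}\label{eq:u}
 (\dd\log u)^2\leq g/N.
\end{equation}
A linear form $\ell$ that is positive on $\C$ satisfies $|\ell(w)|\leq\ell(x)\|w\|_x$. By (2),
\begin{equation}\label{eq:linear}
 |\dd\log\ell|_g\lesssim1.
\end{equation}

\subsection{Square-integrable forms}

Fix $\ell_0\in\C^*$ and identify the projectivization $\Omega$ of $\C$ with $\C\cap\{\ell_0=1\}$. A \emph{double form} of bidegree $(p,q)$ is a $q$-form on $\C$ with values in $\Lambda^pV^*$. The metric $g$ acts on both exterior factors and defines a pointwise norm $|\cdot|_g$. We write $\bdel$ for the exterior derivative of these vector-valued forms.

We identify a $W$-valued $q$-form $\beta$ on $\Omega$ with its radial pullback, a double form of bidegree $(m+1,q)$. The function $|\beta|_g$ is then homogeneous of degree $m+1$, so $|\beta|_g^2u^{-1}\det g$ is homogeneous of degree $-N$. Given a linear form $\ell$ positive on $\C$ and $\theta\geq0$, define
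\begin{equation}\label{eq:norm}
 \|\beta\|_\theta^2=\int_\Omega|\beta|_g^2\,u^{-1}\Bigl(\frac{\ell_0}{\ell}\Bigr)^{\theta}\det g\;\iota_H\dd x,
\end{equation}
where $\dd x$ is the volume form of $V$. By homogeneity, the integral may be computed on any cross-section of the cone. Computing it on $\{u=1\}$, we see that when $\Gamma$ is present
\[
 \|\beta\|_0^2=\int_\Omega|\beta|^2\,\dd\vol
\]
for a $\Gamma$-invariant pointwise norm and volume. Thus $\|\cdot\|_0$ is the $L^2$-norm of Theorem~\ref{thm:support}.

\subsection{The dual domain}

Choose an origin $o\in\Omega$ and identify the chart $\{\ell_0=1\}$ with $\R^n$, so that $o=0$. Put
\[
 b(y,x)=1-\langle y,x\rangle,\qquad
 \Omega^*=\{y\in\R^n:b(y,\cdot)>0\text{ on }\bO\}.
\]
Through $y\mapsto b(y,\cdot)$, the bounded convex domain $\Omega^*$ is the projectivization of $\C^*$. On $\overline{\Omega^*}\times\bO$ the function $b$ is Lipschitz and nonnegative, and it can vanish only on $\partial\Omega^*\times\partial\Omega$. By Theorem~\ref{thm:CY}(3), the map $-\dd\phi$ induces a $\Gamma$-equivariant diffeomorphism
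\[
 \Omega\longrightarrow\Omega^*,\qquad x\longmapsto x^*.
\]

\begin{lemma}\label{lem:dual}
One has $b(x^*,x)\to0$ as $x\to\partial\Omega$.
\end{lemma}

\begin{proof}
On the chart, $-\dd\phi_x=c(x)\,b(x^*,\cdot)$ with $c(x)=-\dd\phi_x(o)$. Evaluation at $x$ gives $c(x)\,b(x^*,x)=N$. By convexity,
\[
 \phi(o)\geq\phi(x)+\dd\phi_x(o-x)=\phi(x)-c(x)+N.
\]
Therefore $c(x)\to+\infty$ at the boundary.
\end{proof}

The quotient $\Omega^*/\Gamma$ is again a closed properly convex projective manifold. For it, the role of $W$ is played by $\Lambda^{m+1}V=W^*$.

\section{Double forms and a weighted estimate}\label{sec:double}

No group is involved in this section.

\subsection{Nakano's inequality}

The following is a weighted version of the Hessian identities of \cite{Akagawa}.

\begin{lemma}\label{lem:Nakano}
Let $\psi$ be a smooth function on $\C$ with positive definite Hessian $\tilde g$. Define norms and adjoints using $\tilde g$ and the measure $\mu=e^{-\psi}\det\tilde g\,\dd x$. Then every compactly supported smooth double form $\omega$ of bidegree $(p,q)$ satisfies
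\[
 \|\bdel\omega\|_\mu^2+\|\bdel^*\omega\|_\mu^2\geq(p+q-N)\|\omega\|_\mu^2.
\]
\end{lemma}

\begin{proof}
On the complex manifold $\C+i(V/\mathbb Z^N)$, consider the K\"ahler form $i\partial\bdel\psi$. It is the curvature form of the trivial line bundle with weight $e^{-\psi}$, and its volume form is a constant multiple of $\det\tilde g$ times Lebesgue measure. The assignment
\[
 \dd x^I\otimes\dd x^J\longmapsto2^{-|I|-|J|}\,\dd z^I\wedge\dd\bar z^J
\]
identifies double forms isometrically with torus-invariant forms having real coefficients. Up to sign, it carries $\bdel$ to the Dolbeault operator. The claim is now the Bochner--Kodaira--Nakano inequality \cite[Chapter~VII]{Dem}. Its curvature term is the Lefschetz commutator, which acts on $(p,q)$-forms by $p+q-N$.
\end{proof}

\subsection{Weighted primitives}

\begin{proposition}\label{prop:weighted}
Let $\ell$ be a linear form positive on $\C$, and let $0\leq\theta<1$. If $\beta$ is a closed $W$-valued form on $\Omega$ of degree $q>m$ with $\|\beta\|_\theta<\infty$, then $\beta=\dd\alpha$ for some $\alpha$ with $\|\alpha\|_\theta<\infty$.
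\end{proposition}

\begin{proof}
Set
\[
 \rho=\log u+\theta\log\ell,\qquad \psi=-\rho-\theta\log\ell_0.
\]
The Hessian of $\psi$ is
\[
 \tilde g=g/N+\theta(\dd\log\ell)^2+\theta(\dd\log\ell_0)^2.
\]
By \eqref{eq:linear} it is bi-Lipschitz to $g$, hence complete. From \eqref{eq:u} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:rho}
 (\dd\rho)^2\leq(1+\theta)\bigl((\dd\log u)^2+\theta(\dd\log\ell)^2\bigr)\leq(1+\theta)\,\tilde g.
\end{equation}
We use $\rho$ and the radial projection to identify $\C$ with $\R\times\Omega$. Then $\partial_\rho=H/(1+\theta)$, and both $\partial_\rho$ and $\dd\rho$ have bounded length. With $\mu$ as in Lemma~\ref{lem:Nakano}, we have
\[
 e^{-2\rho}\mu=u^{-1}(\ell_0/\ell)^\theta\det\tilde g\,\dd x.
\]
Consequently, for families $\alpha_0(\rho),\alpha_1(\rho)$ of $W$-valued forms on $\Omega$ and for $s\in\R$,
\begin{equation}\label{eq:slices}
 \|e^{-s\rho}(\alpha_0+\dd\rho\wedge\alpha_1)\|_\mu^2
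 \asymp\int_\R e^{2(1-s)\rho}\bigl(\|\alpha_0(\rho)\|_\theta^2+\|\alpha_1(\rho)\|_\theta^2\bigr)\,\dd\rho.
\end{equation}

Choose $\lambda\in C_c^\infty(\R)$ with integral one, and put $\tilde\beta=\lambda(\rho)\,\dd\rho\wedge\beta$. This is a closed double form in $L^2(\mu)$ of bidegree $(m+1,q+1)$. In this bidegree the constant in Lemma~\ref{lem:Nakano} is $q-m+1\geq2$. By completeness, $\bBox=\bdel\bdel^*+\bdel^*\bdel$ is essentially self-adjoint, so it is bounded below by $2$. Let
\[
 \eta=\bBox^{-1}\tilde\beta,\qquad \tilde\alpha=\bdel^*\eta.
\]
The form $\bdel^*\bdel\eta=\tilde\beta-\bdel\tilde\alpha$ is closed and orthogonal to all closed forms. Hence $\bdel\tilde\alpha=\tilde\beta$.

We now estimate $\tilde\alpha$ with exponential weights, by Agmon's method. Write $\mathsf D=\bdel+\bdel^*$. For a bounded Lipschitz function $f$, the Leibniz rule gives
\[
 2\|e^f\eta\|_\mu^2\leq\|\mathsf D(e^f\eta)\|_\mu^2
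 =(e^f\tilde\beta,e^f\eta)_\mu+\bigl\||\dd f|_{\tilde g}\,e^f\eta\bigr\|_\mu^2.
\]
Suppose that $|\dd f|_{\tilde g}^2\leq\kappa<2$. This inequality bounds first $\|e^f\eta\|_\mu$, then $\|\mathsf D(e^f\eta)\|_\mu$, and finally $\|e^f\tilde\alpha\|_\mu$, by $C(\kappa)\|e^f\tilde\beta\|_\mu$. By \eqref{eq:rho}, this applies to the truncations of $-s\rho$ whenever $s^2(1+\theta)<2$. Since $\rho$ is bounded on the support of $\tilde\beta$, Fatou's lemma gives $e^{-s\rho}\tilde\alpha\in L^2(\mu)$ for all such $s$.

Because $\theta<1$, we may take $s=1\pm\delta$ for some $\delta>0$. Write $\tilde\alpha=\alpha_0+\dd\rho\wedge\alpha_1$. Then \eqref{eq:slices} yields
\[
 \int_\R e^{2\delta|\rho|}\bigl(\|\alpha_0(\rho)\|_\theta^2+\|\alpha_1(\rho)\|_\theta^2\bigr)\,\dd\rho<\infty,
\]
so both families are integrable in $\rho$. The radial component of the equation $\bdel\tilde\alpha=\tilde\beta$ is $\partial_\rho\alpha_0-\dd\alpha_1=\lambda\beta$. Integrating it over $\R$, we find that $\alpha=-\int_\R\alpha_1(\rho)\,\dd\rho$ is the required primitive.
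\end{proof}

\section{Primitives supported in half-spaces}\label{sec:support}

We return to the closed manifold $M=\Omega/\Gamma$.

\subsection{Control of supports}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Write the chart as $\{\ell_0=1\}$ and extend $\ell$ to a linear form on $V$. Let $\beta$ be the given form. We may assume that the cone $\C'=\C\cap\{\ell>0\}$ is nonempty. A prime marks the objects of Section~\ref{sec:cone} attached to $\C'$.

\emph{Step 1: comparison of metrics.} By definition,
\[
 \|w\|'_x=\max\{\|w\|_x,\ |\ell(w)|/\ell(x)\}.
\]
Theorem~\ref{thm:CY}(2) therefore gives $g'\asymp g+(\dd\log\ell)^2$ on $\C'$. Relative to $g$, the right-hand side has one eigenvalue equal to
\[
 t=1+|\dd\log\ell|_g^2,
\]
and all its other eigenvalues equal one. Hence $\det g'\asymp t\det g$ and $u'\asymp t^{-1/(2N)}u$. The exceptional direction occurs at most once in each exterior factor, so every double form satisfies
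\[
 t^{-2}|\omega|_g^2\lesssim|\omega|_{g'}^2\lesssim|\omega|_g^2.
\]
For large $c$, the forms $c\ell_0\pm\ell$ are positive on $\C$. By \eqref{eq:linear}, it follows that $|\ell|+|\dd\ell|_g\lesssim\ell_0$. Thus $t\lesssim(\ell_0/\ell)^2$, and $\ell/\ell_0$ is Lipschitz for the invariant metric of $\Omega$.

\emph{Step 2: solution on $\Omega'$.} Fix $\theta$ with $1-1/N<\theta<1$, and put
\[
 s=1-\frac1{2N}-\frac\theta2\in\Bigl(0,\frac12\Bigr).
\]
Substituting Step~1 into \eqref{eq:norm}, we obtain
\begin{equation}\label{eq:compare}
 \int_{\Omega'}t^{-s}|\omega|^2\,\dd\vol\lesssim(\|\omega\|'_\theta)^2
\end{equation}
for all $W$-valued forms $\omega$ on $\Omega'$.

Let $B\subset\Omega$ be a compact set whose $\Gamma$-translates cover $\Omega$. For $\gamma\in\Gamma$ and $x\in B$ we have $t(\gamma x)\lesssim\ell_\gamma(x)^{-2}$, uniformly in $\gamma$, where $\ell_\gamma$ is $\ell\circ\gamma$ rescaled to have Euclidean norm one in $V^*$. Since $2s<1$, the integrals $\int_{\gamma B}t^s\,\dd\vol$ are bounded independently of $\gamma$. Extend $\omega$ by zero to $\Omega$. By the Cauchy--Schwarz inequality and \eqref{eq:compare},
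\begin{equation}\label{eq:amalgam}
 \sum_{\gamma\in\Gamma}\Bigl(\int_{\gamma B}|\omega|\,\dd\vol\Bigr)^2\lesssim(\|\omega\|'_\theta)^2.
\end{equation}

On the support of $\beta$, both $t$ and $\ell_0/\ell$ are bounded, so $\|\beta\|'_\theta<\infty$. Proposition~\ref{prop:weighted}, applied to $\C'$, gives a primitive $\alpha'$ of $\beta$ on $\Omega'$ with $\|\alpha'\|'_\theta<\infty$.

\emph{Step 3: extension by zero.} Let $\varphi$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and set $\varphi_j=\varphi(j\ell/\ell_0)$. For large $j$,
\[
 \dd(\varphi_j\alpha')=\beta+\dd\varphi_j\wedge\alpha'\qquad\text{on }\Omega.
\]
By \eqref{eq:linear} for $\C'$, the norms $|\dd\varphi_j|_{g'}$ are uniformly bounded. Dominated convergence gives $\|\dd\varphi_j\wedge\alpha'\|'_\theta\to0$ and $\|\varphi_j\alpha'-\alpha'\|'_\theta\to0$. By \eqref{eq:amalgam}, both limits hold in $L^1_{\mathrm{loc}}(\Omega)$. So the extension of $\alpha'$ by zero satisfies $\dd\alpha'=\beta$ on all of $\Omega$.

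\emph{Step 4: smoothing.} Let $G$ be the Green operator of the Hodge Laplacian on $M$ with coefficients in the flat bundle defined by $W$. Cut off the Schwartz kernel of $\dd^*G$ to a $\delta$-neighborhood of the diagonal. This gives a pseudodifferential operator $T$ of order $-1$ such that
\[
 R=\id-\dd T-T\dd
\]
has a smooth kernel. For small $\delta$, both operators lift to $\Omega$, and they enlarge supports by at most $\delta$. The lift of $T$ is bounded on $L^2$. The lift of $R$ commutes with $\dd$, and $R\alpha'\in L^2$ by \eqref{eq:amalgam}. Therefore $\alpha=R\alpha'+T\beta$ is square integrable, and
\[
 \dd\alpha=R\beta+\dd T\beta=\beta.
\]
Since $\ell/\ell_0$ is Lipschitz, $\alpha$ is supported in $\{\ell\geq-\varepsilon\}$ once $\delta$ is small enough.
\end{proof}

\subsection{The middle degree}

Let $\cH^q(W)$ be the space of $W$-valued harmonic $L^2$-forms of degree $q$ on $\Omega$, and let $\dim_\Gamma$ denote the von Neumann dimension.

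\begin{proposition}\label{prop:index}
One has
\[
 \binom Nm(-1)^m\chi(M)=\dim_\Gamma\cH^m(W)\geq0.
\]
If $\chi(M)=0$, then $\int_\Omega\omega\wedge\omega'=0$ for all closed $L^2$-forms $\omega,\omega'$ of degree $m$ with values in $W^*$ and $W$, respectively.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:weighted} with $\theta=0$, a harmonic $L^2$-form of degree $q>m$ has an $L^2$ primitive. It therefore vanishes, the metric being complete. Thus $\cH^q(W)=0$ for $q>m$. The same proposition on $\C^*$, transported by $x\mapsto x^*$, gives $\cH^q(W^*)=0$ for $q>m$. The Hodge star and the fiber metric identify $\cH^q(W)$ with $\cH^{n-q}(W^*)$. Hence $\cH^q(W)=0$ for all $q\neq m$.

Atiyah's $L^2$-index theorem \cite{Atiyah} equates $\sum_q(-1)^q\dim_\Gamma\cH^q(W)$ with the Euler characteristic of $M$ with flat coefficients in $W$. The latter is $\dim W\cdot\chi(M)$, which proves the formula.

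If $\chi(M)=0$, then $\cH^m(W)=0$. By the $L^2$ Hodge decomposition, $\omega'$ is then an $L^2$-limit of differentials of compactly supported smooth forms. Each of these pairs to zero with the closed form $\omega$.
\end{proof}

\section{The coincidence theorem}\label{sec:coincidence}

The relation $x\in\St(v)$ is closed, so $\St(v)$ and $\Co(v)$ are compact and depend upper semicontinuously on $v$. In particular,
\[
 \cO=\{(v,y)\in\partial\Omega\times\partial\Omega^*:\ b(y,\cdot)>0\text{ on }\St(v)\}
\]
is open. We shall deduce Theorem~\ref{thm:coincidence} from the following statement.

\begin{proposition}\label{prop:fibers}
Suppose that $\cO$ has an open subset $\cU$ whose fibers $\cU_v\subset\partial\Omega^*$ are $(m-2)$-acyclic for all $v\in\partial\Omega$. Then $\chi(M)\neq0$.
\end{proposition}

\subsection{Caps and dual caps}

For $y\in\partial\Omega^*$, $v\in\partial\Omega$ and $t>0$, set
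\[
 P(y,t)=\{x\in\Omega:b(y,x)\leq t\},\qquad
 Q(v,t)=\{x\in\Omega:b(x^*,v)\leq t\}.
\]
These are half-spaces of $\Omega$ and of $\Omega^*$, respectively. Theorem~\ref{thm:support}, applied to both domains, reads as follows.

\begin{lemma}\label{lem:fill}
Let $q>m$ and $t<t'$. A closed $W$-valued $L^2$-form of degree $q$ supported in $P(y,t)$ has an $L^2$ primitive supported in $P(y,t')$. A closed $W^*$-valued $L^2$-form of degree $q$ supported in $Q(v,t)$ has an $L^2$ primitive supported in $Q(v,t')$.
\end{lemma}

In the rest of this section, distances are Euclidean. Let $\widehat P(y,t)$ be the $t$-neighborhood of the union of the segments $[0,x]$ with $x\in P(y,t)$. Let $L(v,t)$ be the $t$-neighborhood of $[0,v]$.

\begin{lemma}\label{lem:separation}
For every compact $Z\subset\cO$ there is $t>0$ such that, for all $(v,y)\in Z$,
\[
 Q(v,t)\cap\widehat P(y,t)=\varnothing,\qquad L(v,t)\cap P(y,t)=\varnothing.
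\]
\end{lemma}

\begin{proof}
Suppose that $x_i\in Q(v_i,t_i)\cap\widehat P(y_i,t_i)$, with $t_i\to0$ and $(v_i,y_i)\to(v,y)\in Z$. We may assume that $x_i\to x$ and $x_i^*\to\eta$. Then $b(\eta,v)=0$, so $\eta\in\partial\Omega^*$, and consequently $x\in\partial\Omega$. By Lemma~\ref{lem:dual}, $b(\eta,x)=0$. Thus $v$ and $x$ lie on a common supporting hyperplane, and $x\in\St(v)$. On the other hand, $x\in[0,x']$ for some $x'\in\bO$ with $b(y,x')=0$. As $x$ is a boundary point, $x=x'$. This contradicts $(v,y)\in\cO$.

If the second assertion failed, we would obtain in the same way a point of $[0,v]$ at which $b(y,\cdot)$ vanishes. That point must be $v$, which is again a contradiction.
\end{proof}

\subsection{Chains in the product}

Let $S_\bullet$ and $S'_\bullet$ be the augmented real singular chain complexes of $\partial\Omega$ and $\partial\Omega^*$. In degree $-1$ each is spanned by the empty simplex $\varnothing$. The operators $\partial_1=\partial\otimes\id$ and $\partial_2=\id\otimes\partial$ on $S_\bullet\otimes S'_\bullet$ commute. We say that a tensor is \emph{carried by} a set if $|\sigma|\times|\tau|$ lies in that set for every basis element $\sigma\otimes\tau$ occurring in the tensor. Here $|\sigma|$ denotes the image of $\sigma$.

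\begin{lemma}\label{lem:staircase}
Let $\cU$ be as in Proposition~\ref{prop:fibers}. There are a fundamental cycle $z$ of $\partial\Omega$ and tensors $z_j\in S_{n-1-j}\otimes S'_j$ carried by $\cU$, for $0\leq j\leq m-1$, such that
\begin{equation}\label{eq:staircase}
 \partial_2z_0=z\otimes\varnothing,\qquad \partial_2z_j=\partial_1z_{j-1}\quad(1\leq j\leq m-1).
\end{equation}
\end{lemma}

\begin{proof}
Start with any fundamental cycle $z$, and suppose that $z_0,\dots,z_{j-1}$ have been constructed. Let $r$ be the value prescribed for $\partial_2z_j$. The preceding equations give $\partial_2r=0$. Write $r=\sum_\sigma\sigma\otimes c_\sigma$, with distinct simplices $\sigma$. Each $c_\sigma$ is then a reduced $(j-1)$-cycle lying in $\cU_v$ for every $v\in|\sigma|$.

Since $j-1\leq m-2$, the cycle $c_\sigma$ bounds a chain in $\cU_v$. For $j=0$ this just says that $\cU_v$ is nonempty. As $\cU$ is open, the same chain lies in all nearby fibers. After sufficiently many barycentric subdivisions in the first factor, we can therefore choose one bounding chain for each small simplex. Summing these gives $z_j$. Subdivision is a chain map, so applying it also to $z,z_0,\dots,z_{j-1}$ preserves the earlier equations.
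\end{proof}

\subsection{An intersection number}

\begin{proof}[Proof of Proposition~\ref{prop:fibers}]
Assume that $\chi(M)=0$. Take $z$ and the $z_j$ from Lemma~\ref{lem:staircase}, and put
\[
 \xi=\partial_1z_{m-1}\in S_{m-1}\otimes S'_{m-1}.
\]
By \eqref{eq:staircase}, $\partial_1\xi=\partial_2\xi=0$. The $z_j$ are carried by a compact set $Z\subset\cO$. Let $t$ be given by Lemma~\ref{lem:separation}, and fix
\[
 0<t_{-1}<t_0<\dots<t_{m-1}=t.
\]
Let $\delta>0$ be small in terms of these numbers. Subdividing in both factors, we may assume that all simplices in $z$ and in the $z_j$ have diameter less than $\delta$. From now on we consider only these finitely many simplices and their faces.

\emph{Step 1: finite cones.} If $\sigma$ is a $p$-simplex of $\partial\Omega$ with vertices $v_0,\dots,v_p$, put $x_i=(1-\delta)v_i$. Convolve the currents of integration over the affine simplices
\[
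 [x_0,\dots,x_p]\qquad\text{and}\qquad[0,x_0,\dots,x_p]
\]
with a mollifier. This produces smooth forms $a(\sigma)$ and $k(\sigma)$, of degrees $n-p$ and $n-p-1$.

For each vertex $y\in\partial\Omega^*$, choose a point $x(y)\in P(y,\delta)$. If $\tau$ is a simplex of $\partial\Omega^*$ with vertices $y_0,\dots,y_p$, define $a'(\tau)$ and $k'(\tau)$ in the same way, with $x_i=x(y_i)$. We use a single mollifier, of radius less than $\delta$ and so small that all these forms have compact support in $\Omega$. Let $k(\varnothing)=k'(\varnothing)$ be the mollified point mass at $0$, and set $a(\varnothing)=a'(\varnothing)=0$.

Write $\partial$ also for the boundary operator on currents, which is $\dd$ up to a sign depending on the degree. Then
\begin{equation}\label{eq:cone}
 \partial a(\sigma)=a(\partial\sigma),\qquad \partial k(\sigma)=a(\sigma)-k(\partial\sigma),
\end{equation}
and likewise for $a'$ and $k'$. For small $\delta$, and for all $v\in|\sigma|$ and $y\in|\tau|$,
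\begin{equation}\label{eq:supports}
 \begin{aligned}
 \supp a(\sigma)&\subset Q(v,t_{-1}),&\qquad \supp k(\sigma)&\subset L(v,t),\\
 \supp a'(\tau)&\subset P(y,t_{-1}),& \supp k'(\tau)&\subset\widehat P(y,t).
 \end{aligned}
\end{equation}
The first inclusion follows from Lemma~\ref{lem:dual} and the bound $b(x^*,v)\leq b(x^*,x)+C|x-v|$. The others follow from the Lipschitz property of $b$ and the convexity of $P(y,t)$.

\emph{Step 2: completing the cones.} Fix $w\in W$ and $w^*\in W^*$ with $w^*(w)=1$, and set $e(\varnothing)=0$. By induction on $p=\dim\sigma\leq m-1$, we construct $W^*$-valued $L^2$-forms $e(\sigma)$ such that
\begin{equation}\label{eq:ends}
 \partial e(\sigma)=a(\sigma)w^*-e(\partial\sigma),\qquad
 \supp e(\sigma)\subset Q(v,t_p)\quad\text{for all }v\in|\sigma|.
\end{equation}
By induction and \eqref{eq:cone}, the right-hand side of the equation is closed. Its degree is $n-p>m$. For a fixed $v\in|\sigma|$ it is supported in $Q(v,t_{p-1}+C\delta)$. For small $\delta$, Lemma~\ref{lem:fill} provides a solution supported in $Q(v,t_p-C\delta)$, and this solution satisfies \eqref{eq:ends}. In the same way we obtain $W$-valued $L^2$-forms $e'(\tau)$, for $\dim\tau\leq m-1$, with
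\[
 \partial e'(\tau)=a'(\tau)w-e'(\partial\tau),\qquad
 \supp e'(\tau)\subset P(y,t)\quad\text{for all }y\in|\tau|.
\]

\emph{Step 3: the intersection number vanishes.} For $\dim\sigma+\dim\tau=n-2$, define
\[
 I(\sigma\otimes\tau)=\int_\Omega k(\sigma)\wedge k'(\tau).
\]
For $\dim\sigma=\dim\tau=m-1$, define also
\[
 J(\sigma\otimes\tau)=\int_\Omega\bigl(k(\sigma)w^*-e(\sigma)\bigr)\wedge\bigl(k'(\tau)w-e'(\tau)\bigr).
\]
Extend both linearly. If $c$ and $c'$ are reduced $(m-1)$-cycles, then $k(c)w^*-e(c)$ and $k'(c')w-e'(c')$ are closed $L^2$-forms of degree $m$. Proposition~\ref{prop:index} gives $J(c\otimes c')=0$. Since $\xi$ is killed by both $\partial_1$ and $\partial_2$, it is a sum of such tensors $c\otimes c'$. Hence $J(\xi)=0$.

If $\sigma\otimes\tau$ occurs in $\xi$, then $|\sigma|\times|\tau|\subset Z$. By Lemma~\ref{lem:separation}, in each of the three terms of $J(\sigma\otimes\tau)$ involving $e$ or $e'$, the two factors have disjoint supports. Thus $J(\sigma\otimes\tau)=I(\sigma\otimes\tau)$, and
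\begin{equation}\label{eq:zero}
 I(\xi)=0.
\end{equation}

\emph{Step 4: the intersection number is $\pm1$.} Let $\sigma\otimes\tau$ occur in $z_j$. By \eqref{eq:supports} and Lemma~\ref{lem:separation},
\[
 a(\sigma)\wedge k'(\tau)=0,\qquad k(\sigma)\wedge a'(\tau)=0.
\]
Apply Stokes' theorem to the compactly supported $(n-1)$-form $k(\sigma)\wedge k'(\tau)$. Using \eqref{eq:cone}, we get
\[
 I(\partial\sigma\otimes\tau)=\pm I(\sigma\otimes\partial\tau),
\]
with a sign depending only on $j$. Hence $I(\partial_1z_j)=\pm I(\partial_2z_j)$ for every $j$, and \eqref{eq:staircase} gives
\[
 I(\xi)=\pm I(z\otimes\varnothing)=\pm\int_\Omega k(z)\,k'(\varnothing).
\]
The function $k(z)$ is the mollified winding number of a piecewise affine cycle, and this cycle is homologous to $z$ within a $C\delta$-neighborhood of $\partial\Omega$. So $k(z)$ equals $\pm1$ on the support of $k'(\varnothing)$. Thus $I(\xi)=\pm1$, contradicting \eqref{eq:zero}.
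\end{proof}

\subsection{From supporting hyperplanes to points}

We use the following elementary fact. Let $Y$ be metrizable, let $A\subset\R^n$ be convex, and let $\Psi\subset Y\times A$ be relatively open, with nonempty convex fibers over $Y$. Then $\Psi\to Y$ is a homotopy equivalence. Indeed, a partition of unity gives a section, and $\Psi$ retracts onto it linearly in each fiber.

\begin{proof}[Proof of Theorem~\ref{thm:coincidence}]
For a compact set $K$, write $h_K(y)=\max_{x\in K}\langle y,x\rangle$. Define
\[
 \cU=\{(v,y)\in\partial\Omega\times\partial\Omega^*:h_{\Co(v)}(y)<h_{K_v}(y)\}.
\]
This set is open, because $\Co(v)$ is upper semicontinuous and $K_v$ is continuous. It is contained in $\cO$, because $h_{K_v}\leq1$ on $\partial\Omega^*$.

Fix $v$ and consider
\[
 \Psi=\{(x,y)\in K_v\times\R^n:\langle y,x\rangle>h_{\Co(v)}(y)\}.
\]
By the separation theorem, its projection to the first factor is $K_v\setminus\Co(v)$. Its projection to the second factor is $\R_{>0}\cdot\cU_v$. Both projections have convex fibers, so $\cU_v$ is homotopy equivalent to $K_v\setminus\Co(v)$. If all these spaces were $(m-2)$-acyclic, Proposition~\ref{prop:fibers} would give $\chi(M)\neq0$. The last assertion of the theorem is the case $K_v=\{f(v)\}$.
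\end{proof}

\section{The Euler characteristic in even dimensions}\label{sec:euler}

It remains to choose suitable families in Theorem~\ref{thm:coincidence}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality is part of Proposition~\ref{prop:index}. Assume that $\chi(M)=0$.

(a) Fix $x\in\Omega$, and let $f(v)$ be the other endpoint of the chord from $v$ through $x$. By Theorem~\ref{thm:coincidence}, $f(v)\in\Co(v)$ for some $v$. By Carath\'eodory's theorem, $f(v)$ is a convex combination, with positive coefficients, of affinely independent points $\zeta_1,\dots,\zeta_r\in\St(v)$. A supporting hyperplane at $f(v)$ contains all the $\zeta_i$. It does not contain $v$, since it misses $x$. Thus $[v,\zeta_1,\dots,\zeta_r]$ is a simplex containing $x$. Its facet opposite to $v$ lies in $\partial\Omega$, and so do the edges $[v,\zeta_i]$.

(b) Let $K\subset\Omega$ be a closed ball, and take $K_v=K$ for all $v$. If $\Co(v)$ misses $K$, then $K\setminus\Co(v)$ is contractible. If $\dim\Co(v)\leq m$, then chains of dimension at most $m-1$ in general position miss $\Co(v)$, so $K\setminus\Co(v)$ is $(m-2)$-acyclic. Theorem~\ref{thm:coincidence} gives a point $v$ for which neither alternative holds.
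\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:strict}]
Suppose that $\chi(M)=0$. In the proof of Theorem~\ref{thm:main}(a), the segments $[v,\zeta_1]$ and $[\zeta_1,f(v)]$ lie in $\partial\Omega$, which contradicts (i). Condition (ii) contradicts Theorem~\ref{thm:main}(a), and (iii) contradicts Theorem~\ref{thm:main}(b).

Assume (iv), and take $K_v=\bO$. If $\Co(v)\subset\partial\Omega$, then $\bO\setminus\Co(v)$ is star-shaped. Otherwise, radial projection from a point of $\Co(v)\cap\Omega$ is a deformation retraction of $\bO\setminus\Co(v)$ onto $\partial\Omega\setminus X$, where $X=\Co(v)\cap\partial\Omega$. Each point of $X$ belongs to $\St(v)$ or is not extreme, so it lies on a boundary segment. Hence $\dim X<m$. By Alexander duality in the $(2m-1)$-sphere, $\partial\Omega\setminus X$ is $(m-2)$-acyclic. This contradicts Theorem~\ref{thm:coincidence}.

Assume (v), let $X$ be the given closed set, and write $\partial\Omega\setminus X=U_0\sqcup U_1$ with $U_0,U_1$ open and nonempty. If $v\in U_i$, then $\St(v)\subset U_i$. In particular $U_i$ contains an extreme point $p_i$ of $\bO$, and $p_i\notin\Co(v)$ for $v\in U_{1-i}$. If $v\in X$, then $v$ is extreme and $\Co(v)=\{v\}$, so $\Co(v)$ misses $[p_0,p_1]$. The same holds for all $v$ in an open neighborhood $G$ of $X$. Choose a continuous map $f:\partial\Omega\to[p_0,p_1]$ equal to $p_1$ on $U_0\setminus G$ and to $p_0$ on $U_1\setminus G$. Then $f(v)\notin\Co(v)$ for all $v$, contradicting Theorem~\ref{thm:coincidence}.
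\end{proof}

\subsection{Examples and the remaining question}

\begin{example}\label{ex:relhyp}
Let $\Gamma$ be hyperbolic relative to a finite, possibly empty, family of proper subgroups. Islam--Zimmer \cite[Theorem~1.7]{IZ}, extending work of Weisman \cite{Weisman}, show that the Bowditch boundary is the quotient of $\partial\Omega$ obtained by collapsing the countably many peripheral limit sets, and that every boundary segment lies in one of these sets. Pull back to $\partial\Omega$ the distance from a point of the Bowditch boundary. The resulting function is continuous and nonconstant, and it takes only countably many values on the union of the boundary segments. A generic intermediate level set therefore satisfies (v). This applies, for instance, to the even-dimensional manifolds of Blayac--Viaggi \cite{BV}.
\end{example}

\begin{example}\label{ex:higher}
The Euler characteristic vanishes when $\Omega$ is reducible. By Hirzebruch's proportionality principle, it also vanishes when $\Omega$ is an irreducible symmetric domain of rank at least two. In both cases $\Co(v)=\bO$ for some $v$, in agreement with Theorem~\ref{thm:coincidence}. If $\C=\C_1\oplus\C_2$ with $\dim\C_1\geq2$, take $v$ to be a ray of $\partial\C_1$; its star contains both factors. If $\C$ is a cone of positive definite Hermitian matrices of size at least three, take $v$ of rank one; its star contains every extreme point.
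\end{example}

We do not know whether a divisible domain other than those of Example~\ref{ex:higher} can be covered by simplices whose edges all lie in its boundary. By Theorem~\ref{thm:main}(a), a negative answer would show that Example~\ref{ex:higher} lists all the equality cases of \eqref{eq:Hopf} among closed properly convex projective manifolds.

\end{document}
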